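\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Modified scattering for massive Yang--Mills--Dirac equations near vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
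We prove global existence, sharp decay and modified scattering for the Yang--Mills--Dirac equations in $\RR^{1+3}$ with massive fermions and an arbitrary compact gauge group. The data are small and coincide with a Coulomb field outside a ball. The decay of the particle density is obtained without any information on the long-range phase. The decay of the curvature then follows from a transport identity on light cones, in which the color density is never differentiated. The energy norms are allowed to grow, and the phase correction is a Wilson line.
\end{abstract}

\section{Introduction}

Consider the Yang--Mills--Dirac system
\begin{equation}\label{YMD}
\begin{cases}
D^\nu F_{\nu\mu}=J_\mu,\\
D_0\psi+\alpha^kD_k\psi+im\beta\psi=0
\end{cases}
\end{equation}
on Minkowski space $\RR^{1+3}$, with signature $(-,+,+,+)$. Here $G$ is a compact Lie group, acting unitarily on a finite dimensional space $V$, and its Lie algebra $\fg$ carries an invariant inner product. The unknowns are a $\fg$-valued connection $D_\mu=\partial_\mu+A_\mu$, with curvature $F_{\mu\nu}=[D_\mu,D_\nu]$, and a spinor $\psi$ with values in $\mathbb{C}^4\otimes V$. The Dirac matrices $\alpha^1,\alpha^2,\alpha^3,\beta$ are Hermitian, anticommute, and square to $1$. The mass $m$ is a positive definite Hermitian operator on $V$ that commutes with $G$. With $\alpha^0=1$, the current is defined by
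\begin{equation}\label{def-J}
\langle J^\mu,X\rangle=\im\langle X\alpha^\mu\psi,\psi\rangle,\qquad X\in\fg,
\end{equation}
Hermitian products being linear in the first argument. For $G=SU(3)$, these are the classical field equations of quantum chromodynamics, with any number of massive quarks.

When $G=U(1)$, the system \eqref{YMD} reduces to the massive Maxwell--Dirac equations, whose small solutions are well understood. Global existence and asymptotic completeness go back to Flato, Simon and Taflin \cite{FST}; see also Psarelli \cite{Ps}. Modified scattering was recently studied by Herr, Ifrim and Spitz \cite{HIS} and by Cho and Lee \cite{CL}. Related abelian models are treated in \cite{KWY,Bor}.

We are interested in non-abelian groups. For massless fermions, Choquet-Bruhat and Christodoulou \cite{CBC} constructed small global solutions by conformal compactification, a method that does not allow a mass. For scalar matter, Eardley and Moncrief \cite{EM} proved global existence for large data. Their proof uses the positivity of the energy, which fails for spinors, and it gives no decay. To our knowledge, even the global existence of small solutions to \eqref{YMD} has been open when $G$ is non-abelian and $m>0$. We prove it here, together with sharp decay and modified scattering, for data that are exactly Coulomb outside a ball.

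The difficulty is the following. A massive field has a density of size $t^{-3}$, which generates a potential of size $t^{-1}$. The interaction is thus long range, as it is for the Coulomb Hartree equation. In the abelian case, the potential only changes the phase of $\psi$, the current does not see this phase, and the equation for $F$ is linear. In the non-abelian case, the phase takes values in $G$ and rotates the current. Each derivative of the current may then cost a factor $\log t$. On the other hand, the self-interaction of the gauge field has the same size as the current, and so a perturbative argument has no room for a loss in the decay of $F$.

Our starting point is the scheme of Nguyen and You \cite{NY} for Hartree equations of infinite rank. They prove sharp decay for the density alone, which needs no phase correction. They deduce sharp decay of the potential, let the energy norms grow slowly, and construct the phase only at the end. In our setting the particle density is still blind to the phase, and it bounds the \emph{size} of the current. The scheme therefore applies, provided that $F$ can be bounded from the size of the current, without its derivatives. Such a bound is the main new step of this paper.

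The remaining tools are classical. Hyperboloids and differential equations along rays were introduced for massive fields by Klainerman \cite{K85}; see also \cite{LM}. We use the first step of the Foldy--Wouthuysen transformation \cite{FW}, and the Gordon decomposition of the current. Our identity on light cones is a gauge covariant form of the Teukolsky equation \cite{Teu}, tested against the harmonics that give the Newman--Penrose constants \cite{NP}. The use of parallel transport along the cone, and of the field equation to avoid a loss of derivatives in it, comes from \cite{EM}; see also \cite{KR}.

\subsection{Main result}

We prescribe smooth data $(A^{\rm in}_k,E^{\rm in}_k,\psi^{\rm in})$ for $(A_k,F_{0k},\psi)$ at the time $t=2$. They are called admissible if they satisfy the Gauss law $\partial_kE^{\rm in}_k+[A^{\rm in}_k,E^{\rm in}_k]=J^0$ and if, for some $Q\in\fg$,
\begin{equation}\label{tail}
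A^{\rm in}=0,\qquad \psi^{\rm in}=0,\qquad E^{\rm in}=\frac{Qx}{4\pi|x|^3}\qquad\text{for }|x|\ge1.
\end{equation}
Every smooth $\psi^{\rm in}$ with compact support in $\{|x|<1\}$ occurs in admissible data. Indeed, take $A^{\rm in}=0$, $Q=\int J^0dx$, and a radial bump $\chi$ of unit mass in this ball. One then adds to the Coulomb field of $Q\chi$ a vector field supported in the ball, with divergence $J^0-Q\chi$.

Inside the light cone, we set
\[
\tau=\sqrt{t^2-|x|^2},\qquad y=\frac{(t,x)}{\tau}\in\HH^3,\qquad t\pm|x|=\tau e^{\pm\rho},
\]
so that $\rho=\rho(y)$ is the hyperbolic distance from $y$ to $(1,0)$. We denote by $\Lambda(y)=\exp(\frac\rho2\frac{x}{|x|}\cdot\alpha)$ the spinor boost, and by $\cU(\tau,y)\in G$ the Wilson line along the ray through $y$:
\begin{equation}\label{def-U}
\partial_\tau\cU=-y^\mu A_\mu(\tau y)\,\cU,\qquad \cU(2,y)=1.
\end{equation}
All implicit constants depend only on $G$, its representation and inner product, and $m$.

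\begin{theorem}\label{thm:main}
There is $\eps_0>0$ such that the following holds for all admissible data with
\[
\eps:=\|(A^{\rm in},E^{\rm in},\psi^{\rm in})\|_{H^{10}(\RR^3)}\le\eps_0.
\]
The system \eqref{YMD} has a smooth solution on $\{t\ge2\}$, unique up to gauge transformations, and
\begin{equation}\label{decay}
|\psi(t,x)|\lesssim\eps\,t^{-3/2},\qquad |F_{\mu\nu}(t,x)|\lesssim\frac{\eps}{\langle t+|x|\rangle\langle t-|x|\rangle}.
\end{equation}
Moreover, in any smooth gauge there is a unique function $\Psi_\infty$ on $\HH^3$ such that, for $\tau\ge2$,
\begin{equation}\label{modified}
\Big|\psi(t,x)-\tau^{-3/2}\Lambda(y)\,\cU(\tau,y)\,e^{-i\tau m\beta}\Psi_\infty(y)\Big|\lesssim\eps\,t^{-3/2}\tau^{-1/16}.
\end{equation}
It satisfies $|\Psi_\infty|\lesssim\eps e^{-2\rho}$ and $\|\Psi_\infty\|_{L^2(\HH^3)}=\|\psi^{\rm in}\|_{L^2(\RR^3)}$.
\end{theorem}

No symmetry is assumed, and the total charge $Q$ need not vanish. The last identity shows that the rate $t^{-3/2}$ is attained unless $\psi^{\rm in}=0$. The rate for $F$ is discussed in Remark \ref{rem-sharp}. We do not treat tails more general than \eqref{tail}, and we do not construct an asymptotic state for the gauge field. The exponent $1/16$ is not optimal.

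\subsection{The iterative norm}

Write $\tau=2e^\sigma$. The Minkowski metric is then $\tau^2(-d\sigma^2+h)$, where $h$ is the metric of $\HH^3$. We use the orthonormal frame of $\HH^3$ obtained from $\partial_1,\partial_2,\partial_3$ by the boost taking $(1,0)$ to $y$, and set
\[
\Psi=\tau^{3/2}\Lambda^{-1}\psi,\qquad E=F(\partial_\sigma,\cdot),\qquad B=-*(F|_{\HH^3}).
\]
From now on, $D$ denotes the covariant derivative along $\HH^3$, including the gauge, Levi-Civita and spin connections. We write $D^n$ for its iterates, $\cD=\alpha^aD_a$, and $\dv$, $\curl$ for the corresponding gauge covariant operators. By the conformal covariance of the Yang--Mills and Dirac operators, \eqref{YMD} becomes
\begin{gather}
D_\sigma E=\curl B-j,\qquad D_\sigma B=-\curl E,\qquad \dv E=q,\qquad\dv B=0,\label{YM}\\
D_\sigma\Psi+\cD\Psi+i\tau m\beta\Psi=0,\label{Dirac}
\end{gather}
where the color density $q$ and the current $j$ are given by \eqref{def-J}, with $\Psi$ in place of $\psi$. The connection preserves all inner products, and $\alpha$, $\beta$, $m$ are parallel. In addition,
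\begin{equation}\label{comm}
[D_\sigma,D_a]=E_a,\qquad [D_a,D_b]=F_{ab}+{\rm Riem}_{ab},
\end{equation}
where the term ${\rm Riem}$ is parallel. A boost of rapidity $\rho$ has norm $e^{\rho/2}$ on spinors and $e^\rho$ on two-forms. Hence
\begin{equation}\label{convert}
|\psi|\le\tau^{-3/2}e^{\rho/2}|\Psi|,\qquad |F_{\mu\nu}|\lesssim\tau^{-2}e^{\rho}(|E|+|B|).
\end{equation}

We put $U=(E,B,\Psi)$ and $\|T\|_{\cH^n}=\sum_{k\le n}\|D^kT\|_{L^2(\HH^3)}$. The symbol $S*T$ stands for any parallel bilinear expression in $S$ and $T$. Kato's inequality $|\nabla|T||\le|DT|$ and the Sobolev inequalities of $\HH^3$ give
\begin{equation}\label{Sob}
\|T\|_{L^4}\lesssim\|T\|_{\cH^1},\qquad\|T\|_{L^\infty}\lesssim\|T\|_{\cH^2},
\end{equation}
with constants independent of the connection.

The local theory, recalled in Section \ref{sec-proof}, provides a smooth solution for small $\sigma\ge0$. At $\sigma=0$ it satisfies
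\begin{equation}\label{initial}
|D^nU|\lesssim\eps e^{-2\rho},\qquad 0\le n\le7.
\end{equation}
As long as it exists, it is the Coulomb solution outside a compact set:
\begin{equation}\label{support}
\Psi=0,\quad B=0,\quad E=\frac{Q\,d\rho}{4\pi\sinh^2\rho},\quad [A,Q]=0\qquad\text{for }\rho\ge\sigma+\log2.
\end{equation}
We measure the solution in the norm
\begin{equation}\label{def-X}
\|U\|_{X_S}=\sup_{0\le\sigma\le S}\Big\{\|e^\rho(E,B)(\sigma)\|_{L^\infty}+e^{-\sigma/16}\|U(\sigma)\|_{\cH^7}\Big\},
\end{equation}
which is finite and continuous in $S$ by \eqref{support}. Throughout Sections \ref{sec-density}--\ref{sec-energy}, we work on $0\le\sigma\le S$ and assume that $\eps$ is small and
\begin{equation}\label{boot}
\|U\|_{X_S}\le\eps_1,\qquad\text{where }\eps\le\eps_1\le\eps^{1/2}.
\end{equation}
Our goal is the a priori bound
\begin{equation}\label{apriori}
\|U\|_{X_S}\le C_0\eps,
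\end{equation}
with $C_0$ independent of $S$, $\eps$ and $\eps_1$.

Section \ref{sec-density} contains the density estimates, Section \ref{sec-curv} the curvature estimates, and Section \ref{sec-energy} the energy estimates. The profile $\Psi_\infty$ is constructed in Section \ref{sec-scat}, and the theorem is proved in Section \ref{sec-proof}.

\section{Density estimates}\label{sec-density}

\begin{lemma}\label{lem-FW}
Set $\widetilde\Psi=\Psi+\frac{1}{2i\tau}m^{-1}\beta\cD\Psi$. Then
\begin{equation}\label{eq-FW}
(D_\sigma+i\tau m\beta)\widetilde\Psi=\cR,\qquad \cR=\frac1{2i\tau}m^{-1}\beta\big(\alpha^aE_a-\cD-\cD^2\big)\Psi.
\end{equation}
In particular, for each $y\in\HH^3$,
\begin{equation}\label{blind}
|\widetilde\Psi(\sigma,y)|\le|\widetilde\Psi(0,y)|+\int_0^\sigma|\cR(\sigma',y)|\,d\sigma'.
\end{equation}
\end{lemma}

\begin{proof}
Since $\cD\beta=-\beta\cD$, we get from \eqref{Dirac} and \eqref{comm} that
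\[
(D_\sigma+i\tau m\beta)\cD\Psi=(\alpha^aE_a-\cD^2)\Psi+2i\tau m\beta\cD\Psi.
\]
As $\partial_\sigma\tau^{-1}=-\tau^{-1}$, this gives
\[
(D_\sigma+i\tau m\beta)\Big(\frac{1}{2i\tau}m^{-1}\beta\cD\Psi\Big)=\cR+\cD\Psi.
\]
Adding \eqref{Dirac} yields \eqref{eq-FW}. The matrix $A_\sigma+i\tau m\beta$ is skew-Hermitian. It therefore drops out of $\partial_\sigma|\widetilde\Psi|^2$, which proves \eqref{blind}.
\end{proof}

The inequality \eqref{blind} plays the role of the diagonal estimate in \cite{NY}: the long-range potential $A_\sigma$ does not appear in it.

\begin{lemma}\label{lem-density}
We have
\begin{equation}\label{Psi-decay}
|\Psi|\lesssim\eps_1e^{-2\rho},\qquad |D\Psi|+|D^2\Psi|\lesssim\eps_1e^{-\rho}e^{\sigma/16},
\end{equation}
and
\begin{equation}\label{R-decay}
|\cR|+|\widetilde\Psi-\Psi|\lesssim\eps_1e^{-2\rho}e^{-\sigma/16}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the supremum of $e^{2\rho}|\Psi|$ on $[0,S]\times\HH^3$, which is finite by \eqref{support}. By \eqref{Sob} and \eqref{boot}, we have $|D^n\Psi|\lesssim\eps_1e^{\sigma/16}$ for $n\le5$.

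Restrict a section $T$ to a unit speed geodesic through $y$. In a parallel frame it becomes a function $g$ with $|g^{(n)}|\le|D^nT|$. The Landau--Kolmogorov inequality $|g'(0)|\lesssim\|g\|_{C^0[-1,1]}^{3/4}\|g\|_{C^4[-1,1]}^{1/4}$ thus gives
\[
|DT(y)|\lesssim\Big(\sup_{{\rm dist}(\cdot,y)\le1}|T|\Big)^{3/4}\Big(\sum_{n\le4}\|D^nT\|_{L^\infty}\Big)^{1/4}.
\]
We apply this to $T=\Psi$ and then to $T=D\Psi$. Since $\rho$ changes by at most $2$ on a ball of radius $2$ about $y$, we obtain
\begin{equation}\label{interp}
|D^n\Psi|\lesssim M^{9/16}\eps_1^{7/16}e^{-9\rho/8}e^{\sigma/16},\qquad n\le2.
\end{equation}
On the support of $\Psi$ we have $e^\rho\le2e^\sigma$. Using also $|E|\le\eps_1$, we deduce
\begin{equation}\label{R-M}
\begin{aligned}
e^{2\rho}\big(|\cR|+|\widetilde\Psi-\Psi|\big)
&\lesssim e^{-\sigma}e^{7\sigma/8}e^{\sigma/16}M^{9/16}\eps_1^{7/16}+e^{-\sigma}\eps_1M\\
&\lesssim e^{-\sigma/16}\big(M^{9/16}\eps_1^{7/16}+\eps_1M\big).
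\end{aligned}
\end{equation}
Together with \eqref{blind} and \eqref{initial}, this yields
\[
M\lesssim\eps+M^{9/16}\eps_1^{7/16}+\eps_1M.
\]
Hence $M\lesssim\eps_1$, by Young's inequality and the smallness of $\eps_1$. Inserting this in \eqref{interp} and \eqref{R-M} concludes the proof.
\end{proof}

The current $j$ does not decay in $\sigma$, but it oscillates. We absorb it in the electric field. Define a $\fg$-valued one-form $p$ by
\[
\langle p_a,X\rangle=\tau^{-1}\im\langle XM_a\Psi,\Psi\rangle,\qquad M_a=\frac1{2i}m^{-1}\beta\alpha^a,
\]
and set
\[
\cF=E+p+iB.
\]
This one-form takes values in $\fg\otimes\mathbb{C}$. We extend the bracket bilinearly to this space, and the inner product to a Hermitian one.

\begin{lemma}\label{lem-source}
The field $\cF$ solves
\begin{equation}\label{eq-cF}
D_\sigma\cF+i\curl\cF=\cJ,\qquad\dv\cF=\cQ,
\end{equation}
with
\begin{equation}\label{source}
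|p|+|\cQ|+|\cJ|+|D\cJ|\lesssim\eps_1^2e^{-2\rho}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{YM}, the equations \eqref{eq-cF} hold with
\[
\cJ=D_\sigma p-j+i\curl p,\qquad\cQ=q+\dv p.
\]
We differentiate $p$ using \eqref{Dirac}. The mass term contributes $\im\langle X\,i[m\beta,M_a]\Psi,\Psi\rangle$ to $\langle D_\sigma p_a,X\rangle$, and $i[m\beta,M_a]=\alpha^a$. Therefore
\[
D_\sigma p=j-p+\tau^{-1}\Psi*D\Psi,
\]
and so $\cJ=\tau^{-1}(\Psi*\Psi+\Psi*D\Psi)$. It follows that
\[
|p|+|Dp|+|\cJ|+|D\cJ|\lesssim\tau^{-1}\sum_{n\le2}|D^n\Psi|^2,\qquad |q|\lesssim|\Psi|^2.
\]
The bound \eqref{source} now follows from \eqref{Psi-decay}.
\end{proof}

We stress that no bound on $Dq$ that is uniform in $\sigma$ is claimed or used.

\section{Curvature estimates}\label{sec-curv}

Fix $\sigma_0\in(0,S]$ and $y_0\in\HH^3$, and let $R=\rho(y_0)$. Let $(r,\omega)\in(0,\infty)\times S^2$ be polar coordinates about $y_0$, so that $h=dr^2+s^2d\omega^2$ with $s=\sinh r$. We shall integrate along the backward light cone
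\[
\mathcal{C}=\{\sigma=\sigma_0-r,\ 0\le r\le\sigma_0\}.
\]

A one-form on $\HH^3$ is written as $\xi=\xi_r\,dr+\xi_\omega$. We regard $\xi_\omega$ as a one-form on the fixed unit sphere, depending on the parameters $\sigma$ and $r$, and we measure it in the unit round metric. The operators $D_\sigma$ and $D_r$ differentiate with respect to these parameters, gauge covariantly. Thus
\begin{equation}\label{polar-size}
|\xi_\omega|\le s|\xi|,\qquad |D_r\xi_\omega|+|\nabla\xi_r|\lesssim\cosh r\,|\xi|+s|D\xi|.
\end{equation}
Here and below, $\nabla$, $\dv_\omega$ and $\Delta_\omega$ are the gauge covariant derivative, divergence and Laplacian of the unit sphere. Let $\star$ be its Hodge operator: $\star e^1=e^2$ and $\star e^2=-e^1$ for a coframe such that $(dr,e^1,e^2)$ is positively oriented. Then
\begin{equation}\label{divcurl}
\begin{aligned}
s^2\dv\xi&=D_r(s^2\xi_r)+\dv_\omega\xi_\omega,\\
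s^2(\curl\xi)_r&=-\dv_\omega\star\,\xi_\omega,\qquad(\curl\xi)_\omega=\star(D_r\xi_\omega-\nabla\xi_r).
\end{aligned}
\end{equation}
The operator $P=\frac12(1-i\star)$ is a parallel orthogonal projection of rank one, and $P\,i\star=-P$. Finally, we set
\[
L=D_\sigma+D_r,\qquad\Lb=D_\sigma-D_r.
\]
Both $\Lb$ and $\nabla$ are tangent to $\mathcal{C}$. Since $F(\partial_r,\cdot)_\omega=\star B_\omega$, the commutators are given by the adjoint action of
\begin{equation}\label{null-comm}
[L,\Lb]=-2E_r,\qquad[L,\nabla]=F_L:=E_\omega+\star B_\omega,\qquad[\Lb,\nabla]=F_{\Lb}:=E_\omega-\star B_\omega.
\end{equation}

\begin{lemma}\label{lem-Teu}
Let $f=\cF_r$, $\Theta=P\cF_\omega$, and
\begin{equation}\label{def-Z}
Z=2D_r\Theta+2\coth r\;\Theta-P\nabla f.
\end{equation}
Then
\begin{equation}\label{eq-Z}
\begin{aligned}
\Lb Z&=\frac2{s^2}\big(P\nabla\dv_\omega+1\big)\Theta+2[E_r,\Theta]-P[F_L,f]\\
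&\quad-P\nabla(\cJ_r+\cQ)+2(D_r+\coth r)P\cJ_\omega.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We write \eqref{eq-cF} in polar coordinates, using \eqref{divcurl}. Add the radial component of the first equation to the second equation, and apply $P$ to the angular component. This gives
\begin{align}
L(s^2f)&=-2\dv_\omega\Theta+s^2(\cJ_r+\cQ),\label{null1}\\
\Lb\Theta&=-P\nabla f+P\cJ_\omega.\label{null2}
\end{align}
Since $L=\Lb+2D_r$, the equation \eqref{null2} shows that
\[
Z=L\Theta+2\coth r\;\Theta-P\cJ_\omega.
\]
Now apply $s^{-2}Ls^2$ to \eqref{null2}. By \eqref{null-comm} and $\Lb(\coth r)=s^{-2}$, the left side becomes
\[
L\Lb\Theta+2\coth r\;\Lb\Theta=\Lb\big(L\Theta+2\coth r\;\Theta\big)-\frac2{s^2}\Theta-2[E_r,\Theta].
\]
By \eqref{null-comm} and \eqref{null1}, the right side becomes
\[
\frac2{s^2}P\nabla\dv_\omega\Theta-P\nabla(\cJ_r+\cQ)-P[F_L,f]+(\Lb+2D_r+2\coth r)P\cJ_\omega.
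\]
Equating the two expressions proves \eqref{eq-Z}.
\end{proof}

Next we construct the test function. Fix unit vectors $X\in\fg$ and $v\in T_{y_0}\HH^3\simeq\RR^3$. Let $\lambda$ be the $\fg$-valued function on $\mathcal{C}$ that satisfies $\Lb\lambda=0$ and equals $X$ at the vertex. Then $|\lambda|=1$. Let
\[
Y=P\,d(v\cdot\omega),
\]
where $d$ is the differential on $S^2$. Since $v\cdot\omega$ is a spherical harmonic of degree one,
\begin{equation}\label{Y}
\dv_\omega Y=-v\cdot\omega,\qquad (P\nabla\dv_\omega+1)Y=0.
\end{equation}
We also introduce $H=|E|+|B|+|p|$ and, on $\mathcal{C}$, the integrals along the generators
\[
I(r,\omega)=\int_0^r\sinh r'\;H\,dr',\qquad K(r,\omega)=\int_0^r\sinh^2r'\;|\Psi|^2\,dr'.
\]

\begin{lemma}\label{lem-test}
On $\mathcal{C}$, we have
\[
|\dv_\omega(Y\lambda)|\lesssim1+I,\qquad
\big|(P\nabla\dv_\omega+1)(Y\lambda)\big|\lesssim s^2H+I+I^2+K.
\]
\end{lemma}

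\begin{proof}
In a smooth gauge, $\lambda$ is a smooth function of $(r,\omega)\in[0,\sigma_0]\times S^2$, and $A_\omega=O(r)$ together with its angular derivatives. Thus $\nabla\lambda$ and $\Delta_\omega\lambda$ vanish at $r=0$. By \eqref{null-comm},
\begin{equation}\label{lambda}
\Lb\nabla\lambda=[F_{\Lb},\lambda],\qquad
\Lb\Delta_\omega\lambda=[\dv_\omega F_{\Lb},\lambda]+2\sum_{k=1}^2[(F_{\Lb})_k,\nabla_k\lambda].
\end{equation}
As $|F_{\Lb}|\lesssim sH$, the first identity gives $|\nabla\lambda|\lesssim I$, and hence the first claim.

The second identity contains a derivative of the curvature, which we remove with the field equation. The radial component of the first equation in \eqref{YM}, combined with the Gauss law and \eqref{divcurl}, gives
\[
\Lb(s^2E_r)=\dv_\omega F_{\Lb}-s^2(q+j_r).
\]
Since $\Lb\lambda=0$, it follows that
\[
\Lb\big(\Delta_\omega\lambda-[s^2E_r,\lambda]\big)=s^2[q+j_r,\lambda]+2\sum_{k=1}^2[(F_{\Lb})_k,\nabla_k\lambda].
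\]
We integrate from the vertex. Using $|q|+|j|\lesssim|\Psi|^2$ and $\int_0^r\sinh r'\,HI\,dr'=I^2/2$, we find
\begin{equation}\label{Lap-lambda}
|\Delta_\omega\lambda|\lesssim s^2H+I^2+K.
\end{equation}

By \eqref{Y}, the terms of $(P\nabla\dv_\omega+1)(Y\lambda)$ with no derivative on $\lambda$ cancel. The terms with one derivative are $O(|\nabla\lambda|)$. The range of $P$ is spanned by the unit vector $n=(e^1-ie^2)/\sqrt2$, and $Y$ is a multiple of $n$. The term with two derivatives is therefore
\[
Y\sum_{k,l}\bar n_kn_l\nabla_k\nabla_l\lambda=\frac12Y\big(\Delta_\omega\lambda-i[F_{12},\lambda]\big),
\]
where $|F_{12}|=s^2|B_r|$. The second claim now follows from \eqref{Lap-lambda}.
\end{proof}

\begin{lemma}\label{lem-mean}
For all $R,r\ge0$,
\[
\int_{S^2}e^{-2\rho(r,\omega)}\,d\omega\lesssim e^{-2\max(R,r)}.
\]
\end{lemma}

\begin{proof}
If $\min(R,r)\le1$, this follows from $\rho\ge|R-r|$. Otherwise, we use the law of cosines $\cosh\rho=\cosh R\cosh r-\sinh R\sinh r\cos\theta$. It shows that the integral equals
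\[
\frac{2\pi}{\sinh R\sinh r}\int_{|R-r|}^{R+r}e^{-2\rho}\sinh\rho\,d\rho\lesssim e^{-R-r-|R-r|},
\]
which is the claimed bound.
\end{proof}

\begin{lemma}\label{lem-curv}
We have $|E|+|B|\lesssim\eps e^{-\rho}$ on $[0,S]\times\HH^3$.
\end{lemma}

\begin{proof}
At $\sigma=0$ this is \eqref{initial}, and so we estimate $\cF$ at the vertex $(\sigma_0,y_0)$ of $\mathcal{C}$. Set
\[
N(r)=\int_{S^2}\langle Z,Y\lambda\rangle(\sigma_0-r,r,\omega)\,d\omega,\qquad 0<r\le\sigma_0.
\]
We first evaluate $N$ at the two ends. Let $\cF_0=\cF(\sigma_0,y_0)$. As $r\to0$, both $\nabla f$ and $\cF_\omega/r$ tend to $d(\cF_0\cdot\omega)$, and so does $D_r\cF_\omega$. Hence $Z\to3P\,d(\cF_0\cdot\omega)$ by \eqref{def-Z}. Integrating by parts and using \eqref{Y}, we get
\begin{equation}\label{N0}
N(0^+)=3\int_{S^2}\langle\cF_0\cdot\omega,X\rangle\,(v\cdot\omega)\,d\omega=4\pi\langle\cF_0\cdot v,X\rangle.
\end{equation}
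At $r=\sigma_0$ we are on the initial hyperboloid. By \eqref{def-Z} and \eqref{polar-size}, we have $|Z|\lesssim\cosh r\,(|\cF|+|D\cF|)$. Thus \eqref{initial} and Lemma \ref{lem-mean} give
\begin{equation}\label{N1}
|N(\sigma_0)|\lesssim\eps e^{\sigma_0-2\max(R,\sigma_0)}\le\eps e^{-R}.
\end{equation}

In between, we have $N'(r)=-\int\langle\Lb Z,Y\lambda\rangle d\omega$, in which we insert \eqref{eq-Z}. The operator $P\nabla\dv_\omega+1$ is symmetric on sections of the range of $P$, and we move it onto $Y\lambda$. We also integrate by parts in the term $P\nabla(\cJ_r+\cQ)$. This removes the only derivative that falls on the color density. Now use $|\Theta|+|F_L|\lesssim sH$, together with \eqref{polar-size}, \eqref{source} and Lemma \ref{lem-test}, to obtain
\begin{equation}\label{Nprime}
|N'(r)|\lesssim\int_{S^2}\Big\{sH^2+\frac Hs\big(I+I^2+K\big)+\eps_1^2e^{-2\rho}\big(\cosh r+I\big)\Big\}d\omega.
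\end{equation}

By \eqref{boot}, \eqref{source} and \eqref{Psi-decay}, we have $H+|\Psi|\lesssim\eps_1e^{-\rho}$. Lemma \ref{lem-mean} then gives
\begin{equation}\label{term1}
\int_{S^2}\big\{sH^2+\eps_1^2e^{-2\rho}\cosh r\big\}d\omega\lesssim\eps_1^2e^{r-2\max(R,r)}=\eps_1^2e^{-R}e^{-|R-r|}.
\end{equation}
The same lemma gives $s\|e^{-\rho}\|_{L^2(S^2)}\lesssim e^{-(R-r)_+}$. By Minkowski's inequality, it follows that
\[
\|I\|_{L^2(S^2)}\lesssim\eps_1w(r),\qquad\|K\|_{L^1(S^2)}\lesssim\eps_1^2w(r),\qquad w(r):=\int_0^re^{-(R-r')_+}dr'.
\]
If $r\le R$, then $w\le\min(r,1)e^{-(R-r)}$. If $r\ge R$, then $w\le\min(r,1+r-R)$. Since $\min(r,1)\lesssim se^{-r}$, in both cases
\[
w\lesssim\langle R-r\rangle,\qquad\frac ws\lesssim\langle R-r\rangle e^{-R}.
\]
Using now the pointwise bound $e^{-\rho}\le e^{-|R-r|}$, we get
\begin{equation}\label{term2}
\int_{S^2}\frac Hs\big(I+I^2+K\big)d\omega\lesssim\eps_1^2e^{-|R-r|}\frac{w+w^2}{s}\lesssim\eps_1^2e^{-R}\langle R-r\rangle^2e^{-|R-r|},
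\end{equation}
and
\begin{equation}\label{term3}
\int_{S^2}e^{-2\rho}I\,d\omega\le e^{-|R-r|}\|e^{-\rho}\|_{L^2(S^2)}\|I\|_{L^2(S^2)}\lesssim e^{-R}\langle R-r\rangle e^{-|R-r|}.
\end{equation}

Combining \eqref{Nprime}--\eqref{term3}, we arrive at
\[
\int_0^{\sigma_0}|N'(r)|\,dr\lesssim\eps_1^2e^{-R},
\]
uniformly in $\sigma_0$. As $X$ and $v$ are arbitrary, \eqref{N0} and \eqref{N1} yield $|\cF_0|\lesssim(\eps+\eps_1^2)e^{-R}$. The lemma follows, since $|p|\lesssim\eps_1^2e^{-\rho}$ and $\eps_1^2\le\eps$.
\end{proof}

\section{Energy estimates}\label{sec-energy}

\begin{lemma}\label{lem-energy}
There are constants $c_n$ such that
\[
\|U(\sigma)\|_{\cH^n}\lesssim\eps\langle\sigma\rangle^{c_n},\qquad0\le n\le7,\quad0\le\sigma\le S.
\]
\end{lemma}

\begin{proof}
The evolution equations in \eqref{YM} and \eqref{Dirac} are symmetric hyperbolic, with parallel coefficients. The mass term is skew-Hermitian and commutes with $D$. By \eqref{support}, all derivatives of $U$ are $O(e^{-2\rho})$ at infinity, which justifies the integrations by parts below. Recall also that $\|U\|_{L^\infty}\lesssim\eps_1\le1$, by \eqref{boot} and \eqref{Psi-decay}.

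For $n=0$, the norm $\|\Psi\|_{L^2}$ is conserved, and
\[
\frac d{d\sigma}\|(E,B)\|_{L^2}\le\|j\|_{L^2}\lesssim\|\Psi\|_{L^\infty}\|\Psi\|_{L^2}\lesssim\eps.
\]
The claim thus holds with $c_0=1$.

Let $n\ge1$, and apply $D^n$ to the equations. By \eqref{comm}, the commutators are sums of terms ${\rm Riem}*D^{n-1}U$ and $D^kU*D^lU$ with $k+l=n-1$. If $k=0$ or $l=0$, we put the undifferentiated factor in $L^\infty$. Otherwise $k,l\le n-2$, and we put both factors in $L^4$. By \eqref{Sob}, this gives
\begin{align}
\frac d{d\sigma}\|D^n\Psi\|_{L^2}&\lesssim\|U\|_{\cH^{n-1}}+\|U\|_{\cH^{n-1}}^2,\label{en1}\\
\frac d{d\sigma}\|D^n(E,B)\|_{L^2}&\lesssim\|U\|_{\cH^{n-1}}+\|U\|_{\cH^{n-1}}^2+\|D^nj\|_{L^2}.\label{en2}
\end{align}
As $j=\Psi*\Psi$, the same argument shows that
\[
\|D^nj\|_{L^2}\lesssim\|\Psi\|_{\cH^n}+\|\Psi\|_{\cH^n}^2.
\]
These inequalities are triangular. Suppose that the claim holds for $n-1$. Integrating \eqref{en1} and using \eqref{initial}, we get $\|\Psi\|_{\cH^n}\lesssim\eps\langle\sigma\rangle^{2c_{n-1}+1}$. Integrating \eqref{en2} then proves the claim for $n$, with $c_n=4c_{n-1}+3$.
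\end{proof}

\section{Scattering ansatz}\label{sec-scat}

In this section, we suppose that the solution exists for all $\sigma\ge0$, and that \eqref{boot} holds for every $S$ with $\eps_1\lesssim\eps$. The Wilson line \eqref{def-U} satisfies $D_\sigma(\cU\Phi)=\cU\partial_\sigma\Phi$ for every spinor $\Phi$, and it commutes with $m\beta$. This suggests the profile
\[
W=e^{i\tau m\beta}\,\cU^{-1}\widetilde\Psi.
\]

\begin{lemma}\label{lem-scat}
The limit $\Psi_\infty(y)=\lim_{\sigma\to\infty}W(\sigma,y)$ exists, and
\begin{equation}\label{scat}
\big|\Psi-\cU e^{-i\tau m\beta}\Psi_\infty\big|\lesssim\eps e^{-2\rho}e^{-\sigma/16}.
\end{equation}
Moreover, $|\Psi_\infty|\lesssim\eps e^{-2\rho}$ and $\|\Psi_\infty\|_{L^2}=\|\Psi(0)\|_{L^2}$.
\end{lemma}

\begin{proof}
Since $\partial_\sigma\tau=\tau$, Lemma \ref{lem-FW} gives $\partial_\sigma W=e^{i\tau m\beta}\cU^{-1}\cR$. By \eqref{R-decay}, the limit exists and
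\[
|W-\Psi_\infty|+|\widetilde\Psi-\Psi|\lesssim\eps e^{-2\rho}e^{-\sigma/16}.
\]
This proves \eqref{scat}. The pointwise bound on $\Psi_\infty$ follows from \eqref{Psi-decay}. The last identity follows from \eqref{scat} and the conservation of $\|\Psi\|_{L^2}$, because $e^{-2\rho}\in L^2(\HH^3)$.
\end{proof}

\begin{remark}\label{rem-sharp}
Let $q_\infty$ be the color density of $\Psi_\infty$. By \eqref{scat}, we have $\|q(\sigma)\|_{L^2}\to\|q_\infty\|_{L^2}$. Commuting \eqref{Dirac} once with $D$ gives
\[
\frac d{d\sigma}\|D\Psi\|_{L^2}\lesssim\big(1+\|(E,B)\|_{L^\infty}\big)\|\Psi\|_{L^2}\lesssim\eps.
\]
The Gauss law then implies
\[
\|q\|_{L^2}^2=-\int_{\HH^3}\langle E,Dq\rangle\lesssim\|E\|_{L^\infty}\|\Psi\|_{L^2}\|D\Psi\|_{L^2}\lesssim\eps^2\langle\sigma\rangle\|E\|_{L^\infty}.
\]
Thus, if $q_\infty\ne0$, the norm $\|E(\sigma)\|_{L^\infty}$ is at least a positive multiple of $1/\sigma$ for large $\sigma$. The bound on $\|E\|_{L^\infty}$ in Lemma \ref{lem-curv} is then optimal up to one factor of $\log\tau$. In particular, this norm is not integrable in $\sigma$, and the interaction is of long range.
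\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec-proof}

We begin with the local theory. In the gauge $A_0=0$, we treat the magnetic field as an independent unknown. The connection, the electric and magnetic fields, and the spinor then solve a semilinear symmetric hyperbolic system with quadratic nonlinearities and propagation speed at most one. The same is true of \eqref{YM}--\eqref{Dirac} in the gauge $A_\sigma=0$, where we add the equation $\partial_\sigma A=E$. In both cases the constraints are propagated. Indeed, in the notation of the second case, the evolution equations give $\partial_\sigma(B+*F|_{\HH^3})=0$, and then $\partial_\sigma(\dv E-q)=0$.

We use the following standard facts on such systems; see \cite[Chapter 16]{Tay}. Smooth data give rise to a smooth local solution, which is unique in domains of dependence. The solution can be continued as long as it remains bounded. Data that are small in $H^9(\RR^3)$ give a solution on a unit time interval, whose $H^9$ norm is at most a constant multiple of that of the data.

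We first work in the gauge $A_0=0$. The solution exists for $2\le t\le3$. It is $O(\eps)$ in $C^7$ there, time derivatives being recovered from the equations. In the region $|x|\ge t-1$, it agrees with the explicit solution
\[
\psi=0,\qquad A_k=(t-2)\frac{Qx_k}{4\pi|x|^3},\qquad F=\frac{Q}{4\pi|x|^2}\,dt\wedge d|x|,
\]
which we use to extend it to all $t\ge2$ in that region. The solution is now defined at all points with $t\ge2$ and $t^2-|x|^2\le5$. In particular, it induces data on the hyperboloid $\tau=2$. Note that $|Q|\lesssim\eps$ and $dt\wedge d|x|=\tau^2d\sigma\wedge d\rho$, and that $|x|\ge t-1$ means $\rho\ge\sigma+\log2$. Hence these data satisfy \eqref{initial}.

Next, we solve \eqref{YM}--\eqref{Dirac} with these data, in the gauge $A_\sigma=0$. Finite speed of propagation gives \eqref{support}, and reduces the problem to a compact region on each bounded interval of $\sigma$. Let $[0,S_*)$ be the maximal interval of existence. Under the assumption \eqref{boot}, Lemmas \ref{lem-curv} and \ref{lem-energy} give
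\[
\|U\|_{X_S}\lesssim\eps+\eps\sup_{\sigma\ge0}e^{-\sigma/16}\langle\sigma\rangle^{c_7}\lesssim\eps,
\]
which is \eqref{apriori}. Increasing $C_0$, we may assume that $C_0\ge1$ and $\|U\|_{X_0}\le C_0\eps$. Take $\eps_1=2C_0\eps$, with $\eps$ so small that $\eps_1\le\eps^{1/2}$. By continuity, \eqref{apriori} holds for all $S<S_*$. Thus $U$ is bounded, and so is $A$ on bounded intervals of $\sigma$, because $\partial_\sigma A=E$. It follows that $S_*=\infty$.

By uniqueness, the two solutions are related on their overlap by the gauge transformation \eqref{def-U}. They therefore define a smooth solution on all of $\{t\ge2\}$. Parallel transport along the lines $x={\rm const}$ puts it in the gauge $A_0=0$, in which it is unique.

For $\tau\ge2$, we combine \eqref{convert} with Lemmas \ref{lem-density} and \ref{lem-curv} to get
\[
|\psi|\lesssim\eps(\tau e^\rho)^{-3/2}=\eps(t+|x|)^{-3/2},\qquad|F_{\mu\nu}|\lesssim\eps\tau^{-2}=\frac{\eps}{(t+|x|)(t-|x|)}.
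\]
This proves \eqref{decay} in the region where $\tau\ge2$ and $|x|\le t-1$. For $|x|\ge t-1$, it follows from the explicit formula. The remaining points satisfy $t\le3$, and are covered by the local theory.

Finally, we multiply \eqref{scat} by $\tau^{-3/2}\Lambda(y)$, whose norm is $\tau^{-3/2}e^{\rho/2}$. This gives \eqref{modified}. Letting $\tau\to\infty$ in \eqref{modified}, with $y$ fixed, shows that $\Psi_\infty$ is unique. The current $\langle\alpha^\mu\psi,\psi\rangle$ is conserved, and its flux through the hyperboloid $\tau=2$ is $\|\Psi(0)\|_{L^2(\HH^3)}^2$. Hence, by Lemma \ref{lem-scat},
\[
\|\Psi_\infty\|_{L^2(\HH^3)}=\|\Psi(0)\|_{L^2(\HH^3)}=\|\psi^{\rm in}\|_{L^2(\RR^3)}.
\]
The theorem is proved. \qed

\end{document}
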